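\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\con}{\mathrm{con}}
\DeclareMathOperator{\Spec}{Spec}
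\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coind}{coind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Th}{Th}

\title{Equivariant complex bordism and the Balmer spectrum\\ for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a compact Lie group. We show that the Balmer spectrum of compact $G$-spectra is the quotient, formed in spectral spaces, of the Zariski spectrum of the $G$-equivariant complex bordism ring by its cooperations, and that complex bordism homology is the universal support theory. This extends a theorem of Hausmann and Meier from abelian groups to all compact Lie groups. On the way we prove that all restriction maps between equivariant complex bordism rings are integral, and we determine the topology of the Balmer spectrum for every compact Lie group.
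\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Does complex bordism still govern equivariant stable homotopy theory when the group is not abelian?

For the trivial group, the thick subcategory theorem of Hopkins and Smith \cite{HS98} says that $MU$-homology identifies the Balmer spectrum \cite{Bal05} of compact spectra with the space $|\MM_{FG}|$ of points of the moduli stack of formal groups. Hausmann and Meier \cite{HM} proved the same for every abelian compact Lie group $A$, with tom Dieck's $MU_A$ \cite{tD70} and the stack $\MM^A_{FG}$ of $A$-equivariant formal groups in place of $MU$ and $\MM_{FG}$. Their proof has two main inputs: the identification of $\pi_*^AMU_A$ with the equivariant Lazard ring \cite{Hau22}, and the computation of the Balmer spectrum for abelian groups \cite{BS17,BHN19,BGH20}.

Neither input is available for a general compact Lie group $G$, but the statement still makes sense. Let $MUP_G$ be the $2$-periodic form of $MU_G$, and consider the two unit maps
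\[ \eta_L,\eta_R\colon\ L_G=\pi_0^GMUP_G\longrightarrow S_G=\pi_0^G(MUP_G\wedge MUP_G). \]
We write $|\MM_G|$ for the quotient of $\Spec L_G$ that identifies the two images of each point of $\Spec S_G$. Its topology is generated by the subsets whose preimage in $\Spec L_G$ is open and quasi-compact. For abelian $A$ this is the space $|\MM_{FG}^A|$. Our main result, stated in more detail as Theorem \ref{thm:introsupport}, removes the hypothesis on the group.

\begin{thm}\label{thm:main}
For every compact Lie group $G$, complex bordism homology induces a homeomorphism from $|\MM_G|$ to the Balmer spectrum $\Spec(\Sp_G^c)$ of compact $G$-spectra.
\end{thm}

The theorem is new already for finite groups, where the analog of \cite{HM} is recorded as unknown in \cite[Section 1.2]{BHLM26}. For groups of positive dimension the topology of the target was open as well. Barthel, Greenlees and Hausmann \cite{BGH20} found its points and reduced its topology to the inclusions between prime ideals. They determined these for abelian groups, and for general $G$ away from finitely many primes; the rational case is due to Greenlees \cite{Gre19}. For finite groups, the answer proposed by Kuhn and Lloyd \cite{KL24} was recently obtained in a preprint of OpenAI \cite{Ope26} and by Burklund, Hausmann, Levy and Meier \cite{BHLM26}. We determine the inclusions for all compact Lie groups at all primes. Our argument assumes only the abelian case.

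\subsection{Prime ideals and statement of results}

We write the points of $|\MM_{FG}|$ as pairs $(p,n)$ of a prime $p$ and a height $n\in\N\cup\{\infty\}$, with all pairs $(p,0)$ identified. Let $\Sub(G)$ be the space of closed subgroups of $G$. In the absence of a moduli interpretation of $L_G$, we find the points of $|\MM_G|$ by means of the following analog of the finiteness theorems of Segal \cite{Seg68} for representation rings and of Quillen \cite{Qui71} for cohomology.

\begin{thm}[Theorems \ref{thm:integral} and \ref{thm:points}]
For every closed subgroup $H\subseteq G$, the restriction map $L_G\to L_H$ is integral. Every prime ideal of $L_G$ is pulled back from the geometric fixed points at a closed subgroup, which is unique up to conjugacy. This yields a bijection $|\MM_G|\cong\Sub(G)/G\times|\MM_{FG}|$.
\end{thm}

The points of the Balmer spectrum are indexed by the same set. They are the ideals
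\[ P^G_{H,p,n}=\{X\in\Sp_G^c\mid K(n)_*(\Phi^HX)=0\}, \]
where $K(n)$ is Morava $K$-theory at $p$, $K(0)=H\Q$ and $K(\infty)=H\mathbb F_p$. To describe their inclusions, let $H^\circ$ denote the identity component of $H$, and $H^{(p)}$ the smallest open normal subgroup of $p$-power index. A subgroup is \emph{cotoral} if it is normal and the quotient is a torus. For $K\subseteq H$, consider chains
\[ K=K_0\lhd K_1\lhd\dots\lhd K_s=H \]
of closed subgroups in which each quotient is a torus or a cyclic $p$-group. We let $\ell_p(H,K)$ be the least number of non-trivial finite quotients in such a chain, and $\ell_p(H,K)=\infty$ if there is no chain. This number is computed in a finite group: if $K$ is cotoral in $KH^\circ$, it equals $\ell_p(\pi_0H,KH^\circ/H^\circ)$, and otherwise it is infinite (Lemma \ref{lem:length}).

\begin{thm}[Theorem \ref{thm:inclusions}]\label{thm:introinclusions}
We have $P^G_{K,p,m}\subseteq P^G_{H,p,n}$ if and only if $K$ is conjugate to a subgroup $K'\subseteq H$ such that
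\begin{enumerate}
\item $m<\infty$ and $m\geq n+\ell_p(H,K')$, or
\item $m=\infty$ and $K'^{(p)}$ is cotoral in $H^{(p)}$.
\end{enumerate}
\end{thm}

The second case is not a limit of the first. Take $p=2$, $G=O(2)$, and let $K$ be generated by a reflection. If $X$ is compact and $\Phi^KX$ is $2$-locally trivial, then so is $\Phi^GX$. Yet for every finite $m$ there is a compact $X$ such that $\Phi^KX$ is $K(m)$-acyclic and $\Phi^GX$ is rationally non-trivial. In terms of type functions, the answer takes a uniform shape.

\begin{thm}[Corollary \ref{cor:types}]
A function $f\colon\Sub(G)/G\to\N\cup\{\infty\}$ is of the form $H\mapsto\type(\Phi^HX)$ for a compact $p$-local $G$-spectrum $X$ if and only if it is locally constant and, for all $K\lhd H$,
\[ f(K)\leq f(H)\ \text{ if $H/K$ is a torus},\qquad f(K)\leq f(H)+1\ \text{ if $H/K$ is a cyclic $p$-group}. \]
\end{thm}

We can now make Theorem \ref{thm:main} precise. Call a subset of $\Spec L_G$ \emph{invariant} if its two preimages in $\Spec S_G$ agree. For a compact $G$-spectrum $X$, set
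\[ \supp_{MU}(X)=\{\fp\in\Spec L_G\mid (MUP_G)_\fp\wedge X\neq0\}. \]
As in \cite{HM}, this is the support of the Mackey functor valued homology of $X$.

\begin{thm}[Theorem \ref{thm:support}]\label{thm:introsupport}
The subsets $\supp_{MU}(X)$ are exactly the invariant subsets of the form $V(I)$ with $I\subseteq L_G$ finitely generated. The resulting support theory with values in $|\MM_G|$ is the universal one.
\end{thm}

For abelian groups, \cite{HM} gives two further descriptions of this space: as the quotient of $\Spec L_G$ in topological spaces, and as the space of invariant prime ideals. We determine exactly how far each of them extends. In particular, the word `quasi-compact' cannot be omitted from the definition of $|\MM_G|$ in general, although it can be for all finite groups.

\begin{thm}[Theorems \ref{thm:quotient} and \ref{thm:invariantprimes}]
\leavevmode
\begin{enumerate}
\item The topology of $|\MM_G|$ is the quotient topology from $\Spec L_G$ if and only if $G^\circ$ is central in $G$.
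\item Every point of $|\MM_G|$ is represented by an invariant prime ideal if and only if $G$ is abelian.
\end{enumerate}
\end{thm}

The main step towards Theorem \ref{thm:introinclusions} is to show that an inclusion which cannot be factored comes from an abelian subquotient. Several ingredients of this step have predecessors. Ruling out an inclusion by splitting a localized object is a strategy of Balmer and Sanders \cite[Section 9]{BS17}, and it is also used in \cite{Ope26}. The reduction to abelian groups through the projective bundle theorem goes back to \cite{Qui71,HKR00,MNN19}, and it also enters \cite{BHLM26}. That theorem gives a splitting only after smashing with $MU$. To return to compact spectra we use the insight of Kuhn and Lloyd \cite{KL24} that inclusions of primes force inequalities between dimensions. Our addition is to play these inequalities against the subexponential growth of the skeleta of $MU$.

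\section{Equivariant bordism rings}

In this section we fix notation and collect the properties of equivariant complex bordism that we need. General references are \cite{tD70,LMS86,Sin01,Sch18}.

\subsection{Subgroups}\label{sec:subgroups}

Subgroups are always closed, and representations are finite-dimensional and unitary. We write $[G,G]$ for the closed commutator subgroup and $W_GH=N_GH/H$. Subgroups satisfy the descending chain condition, which allows us to argue by induction on a group. No subgroup is conjugate to a proper subgroup of itself.

A bi-invariant metric on $G$ induces the Hausdorff metric on $\Sub(G)$. We use the following facts from \cite[Section 5.6]{tD79}. The spaces $\Sub(G)$ and $\Sub(G)/G$ are compact Hausdorff. The subgroups that are subconjugate to a given one form a closed set. Every subgroup close to $H$ is conjugate to a subgroup of $H$ by an element close to $1$. Consequently, if $Y$ is an $H$-representation or a finite $H$-CW complex, then every subgroup close enough to $H$ is conjugate to some $J\subseteq H$ with $Y^J=Y^H$.

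\begin{lemma}\label{lem:rep}
Let $C\subseteq G$ be normal and let $K$ be a subgroup not containing $C$. Then there is an irreducible $G$-representation $V$ with $V^C=0$ and $V^K\neq0$. If $C=[G,G]$, then $\dim V\geq2$.
\end{lemma}
\begin{proof}
The group $C$ acts non-trivially on $G/K$, hence on some irreducible summand $V$ of $L^2(G/K)$. The subrepresentation $V^C$ must vanish, and $V^K\neq0$ by Frobenius reciprocity. Characters are trivial on $[G,G]$, which gives the last claim.
\end{proof}

\subsection{Basic definitions}

For a representation $U$, let $\Th(U)$ be the Thom space of the tautological bundle over the Grassmannian of complex subspaces of $U\oplus U$ of all dimensions. Direct sum defines associative and commutative products $\Th(U)\wedge\Th(U')\to\Th(U\oplus U')$, and the fiber over $U\oplus0$ defines a unit $S^U\to\Th(U)$. These spaces form the ring spectrum $MUP_G\simeq\bigvee_{k\in\Z}\Sigma^{2k}MU_G$.

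We treat $L_G$ and $S_G$ together. Fix $r\in\{1,2\}$, and put $E=MUP^{\wedge r}$ and $R_G=\pi_0^GE$. The homotopy groups of $E$ are $2$-periodic, and for $i\geq0$ they are given by
\[ \pi_i^GE=\operatorname{colim}_U\,[S^i\wedge S^{rU},\Th(U)^{\wedge r}]^G. \]
The commutative rings $R_G$ are contravariantly functorial in $G$, and inner automorphisms act trivially. For the trivial group we write $L$ and $S$. These rings classify formal group laws and their (not necessarily strict) isomorphisms. Every $L_G$ is an $L$-algebra by inflation.

\subsection{Euler classes and geometric fixed points}

The first smash factor provides Thom isomorphisms, and so every representation $U$ has an Euler class $e_U\in R_G$. Euler classes are natural and multiplicative, and $e_U=0$ if $U^G\neq0$. The unit sphere $S(U)$ gives the exact Gysin sequence of $R_G$-modules
\begin{equation}\label{eq:gysin}
\dots\to\pi_i^GE\xrightarrow{e_U}\pi_i^GE\to E_G^{-i}(S(U))\to\pi_{i-1}^GE\xrightarrow{e_U}\pi_{i-1}^GE\to\cdots.
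\end{equation}
If $U$ is a surjective character $\chi\colon G\to\T$ to the circle group, the second map is restriction to $\ker\chi$.

\begin{lemma}\label{lem:divisible}
Let $U^G=0$. There are finitely many proper subgroups $K_1,\dots,K_s$ such that every $x\in R_G$ restricting to zero at all $K_i$ has a power divisible by $e_U$.
\end{lemma}
\begin{proof}
Take the isotropy groups of the cells in a finite $G$-CW structure on $S(U)$. By induction over the cells, $x$ acts nilpotently on $E_G^*(S(U))$. Now use \eqref{eq:gysin}.
\end{proof}

For a normal subgroup $C$, let $\Phi^C\pi_*^GE$ be the localization of $\pi_*^GE$ at all $e_U$ with $U^C=0$. By Lemma \ref{lem:rep}, the colimit of the corresponding spheres $S^U$ is a model for $\widetilde E\FF$, where $\FF$ is the family of subgroups not containing $C$. Hence, by \cite[Section II.9]{LMS86}, passing to $C$-fixed points gives an isomorphism
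\begin{equation}\label{eq:fixed}
\Phi^C\pi_i^GE\cong\operatorname{colim}_U\,[S^i\wedge S^{rU^C},(\Th(U)^C)^{\wedge r}]^{G/C}.
\end{equation}
For $C=G$ these are the homotopy groups of the geometric fixed points. We denote their degree zero part by $\Phi^GR$, and for $H\subseteq G$ we write
\[ \phi_H\colon R_G\xrightarrow{\res^G_H}R_H\to\Phi^HR. \]
By \cite{tD70} and \cite[Section 4]{Sin01}, the spectrum $\Phi^GMUP_G$ is a free $MUP$-module on even generators, and
\begin{equation}\label{eq:geometric}
\Phi^GL\cong L[e_V^{\pm1},b_i^V\mid i\geq1,\ V\text{ non-trivial irreducible}].
\end{equation}
Freeness implies that
\begin{equation}\label{eq:geometricS}
\Phi^GS\cong\Phi^GL\otimes_LS\otimes_L\Phi^GL.
\end{equation}

The next lemma is where non-abelian groups differ from abelian ones.

\begin{lemma}\label{lem:inverse}
Let $V$ be an irreducible $G$-representation of dimension at least $2$. There is a class $c_V\in R_G$ such that $\phi_H(e_Vc_V)=1$ for every subgroup $H$ on which $V$ remains irreducible.
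\end{lemma}
\begin{proof}
Let $c_V$ be the Pontryagin--Thom class of the projective space $\bP(V\oplus\C)$. Its only $H$-fixed point is the line $0\oplus\C$, and the tangent representation there is $V$. The fixed point formula of \cite{tD70} says that an isolated fixed point contributes the inverse of the Euler class of its tangent representation. Thus $\phi_H(c_V)=\phi_H(e_V)^{-1}$.
\end{proof}

\begin{construction}\label{con:rho}
Let $C\subseteq G$ be normal. A point of $\Th(U)^C$ other than the base point is a pair $(X,v)$ of a $C$-invariant subspace $X$ and a vector $v\in X^C$. Sending it to $(X^C,v)$ defines $G/C$-maps $\Th(U)^C\to\Th(U^C)$ that respect products and units. Taking fixed points of representatives therefore gives a map of $L$-algebras
\[ \rho\colon L_G\to L_{G/C}. \]
It commutes with restriction to subgroups containing $C$. The class $e_U$ is represented by the map $S^U\to\Th(U)$, $u\mapsto(U\oplus U,(u,0))$, and so $\rho(e_U)=e_{U^C}$.
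\end{construction}

\subsection{Transfers and norms}

For subgroups $N,K\subseteq G$, the degree zero transfer $\tr_N^G\colon R_N\to R_G$ satisfies Feshbach's double coset formula \cite[Theorem 3.4.9]{Sch18}
\begin{equation}\label{eq:doublecoset}
\res^G_K\tr_N^G=\sum_M\chi^\sharp(M)\cdot\tr^K_{K\cap gNg^{-1}}\circ\, g_*\circ\res^N_{g^{-1}Kg\cap N}.
\end{equation}
Here $M$ runs over the finitely many components of the orbit type manifolds of $K\backslash G/N$, the element $g$ represents a point of $M$, and $\chi^\sharp$ is the Euler characteristic with compact supports.

\begin{lemma}\label{lem:transfer}
Let $H\subseteq G$ and $N=N_GH$. There is an $N$-representation $U$ with $U^H=0$ such that
\[ \res^G_H\tr_N^G(e_Uy)=\res^N_H(e_Uy)\qquad\text{for all }y\in R_N. \]
Given a subgroup $K$ that contains no conjugate of $H$, we can also arrange that $\res^G_K\tr_N^G(e_U)=0$.
\end{lemma}
\begin{proof}
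Fix representatives $g$ in the formula \eqref{eq:doublecoset} for restriction to $H$. For each of them with $H\not\subseteq g^{-1}Hg$, Lemma \ref{lem:rep} gives an $N$-representation without $H$-fixed vectors whose Euler class restricts to zero at $g^{-1}Hg\cap N$. If $U$ contains these representations, the corresponding terms vanish on $e_Uy$. In any remaining term we have $g\in N$. The coset $N$ is an isolated point of $(G/N)^H$, because $(\Lie G)^H\subseteq\Lie N$. It therefore forms a component $M$ by itself, which contributes $\res^N_H(e_Uy)$.

For $K$ as in the statement, no group $g^{-1}Kg\cap N$ contains $H$. Enlarging $U$ in the same way makes all terms of the formula for $K$ vanish.
\end{proof}

The next lemma uses the norm construction of Greenlees and May \cite{GM97}.

\begin{lemma}\label{lem:norm}
If $H$ is normal of finite index in $N$, then $\res^N_H\colon R_N\to R_H$ is integral.
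\end{lemma}
\begin{proof}
Let $y\in R_H$ be represented by $f\colon S^{rU}\to\Th(U)^{\wedge r}$, and let $H\subseteq N'\subseteq N$. Smashing the translates of $f$ indexed by $N'/H$ and multiplying gives an $N'$-map $S^{rU'}\to\Th(U')^{\wedge r}$ with $U'=\ind_H^{N'}U$. Its class restricts to $\prod_{g\in N'/H}g_*y$.

Any subset $B\subseteq N/H$ is a union of free orbits of its stabilizer $N_B/H$. By the above, $\prod_{b\in B}b_*y$ is the restriction of some $z\in R_{N_B}$. The sum of these products over the translates of $B$ equals $\res^N_H\tr_{N_B}^Nz$. Hence the monic polynomial $\prod_{g\in N/H}(t-g_*y)$ has its coefficients in the image of $R_N$.
\end{proof}

\section{Integrality of restriction maps}

This section is devoted to the following theorem.

\begin{thm}\label{thm:integral}
For every subgroup $H\subseteq G$, the restriction maps $L_G\to L_H$ and $S_G\to S_H$ are integral.
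\end{thm}

We climb from $H$ to $G$ through a maximal torus of $W_GH$, the normalizer of that torus, and $N_GH$. Transfers and norms will take care of all steps but the first.

\subsection{Cotoral subgroups}

Let $H$ be cotoral in $J$. As $J$ acts trivially on $\Lie(J/H)$, the map $(\Lie J)^J\to\Lie(J/H)$ is surjective, and so $J=HZ$ for a central torus $Z$. Central elements act by scalars on irreducible representations, and characters of $H\cap Z$ extend to $Z$. It follows that irreducible $J$-representations remain irreducible over $H$, and that every $H$-representation extends to $J$.

We write $\overline R_*(J)$ for the localization of $\pi_*^JE$ at the Euler classes of all irreducible representations of dimension at least $2$. By the preceding paragraph, $\overline R_*(H)$ is the corresponding localization of the $R_J$-module $\pi_*^HE$. For abelian groups nothing is inverted, and the next statement is contained in \cite{Hau22}.

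\begin{prop}\label{prop:regular}
Let $\chi\colon J\to\T$ be a surjective character with kernel $H$. Then $e_\chi$ is a non-zero divisor in $\overline R_*(J)$, and $\overline R_*(J)\to\overline R_*(H)$ is surjective.
\end{prop}
\begin{proof}
The two claims are equivalent by \eqref{eq:gysin}. Choose a central circle $Z\cong\T$ in $J$ on which $\chi$ has degree $k>0$. Keeping $J$ and $Z$ fixed, we argue by induction on $k$. The group $C=H\cap Z$ is central and cyclic of order $k$, and $J=HZ$.

We first show that $\Phi^C\pi_*^JE\to\Phi^C\pi_*^HE$ is surjective. By \eqref{eq:fixed}, a class in the target is represented by an $H/C$-map
\[ f\colon S^i\wedge S^{rU^C}\to(\Th(U)^C)^{\wedge r} \]
for an $H$-representation $U$. Write $U=\bigoplus_{0\leq j<k}U_j$, where $c\in C$ acts on $U_j$ by $c^j$. We extend the action to $J$ by letting $z\in Z$ act on $U_j$ by $z^j$. Then $C$ and $Z$ have the same invariant subspaces and the same fixed vectors in $U\oplus U$. Thus $Z$ acts trivially on the source and the target of $f$. So $f$ is a $J/C$-map, and it represents a preimage.

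By the localized Gysin sequence, $e_\chi$ is a non-zero divisor in $\Phi^C\pi_*^JE$. Now suppose that $e_\chi x=0$ in $\overline R_*(J)$. Then $x$ is annihilated by a product of Euler classes of irreducible representations without $C$-fixed vectors. Discarding units, we find that $x$ is annihilated by a product of classes $e_\psi$, where each $\psi$ is a character whose degree on $Z$ is not divisible by $k$. For $a\in\Z$, the difference $e_\psi-e_{\psi\chi^a}$ restricts to zero at $H$. It is therefore a multiple of $e_\chi$ and annihilates $x$. So we may assume that each $\psi$ has degree strictly between $0$ and $k$. If $k=1$, the product is empty. Otherwise its factors are non-zero divisors by induction. In both cases $x=0$.
\end{proof}

\begin{cor}\label{cor:cotoral}
If $H$ is cotoral in $J$, then $\phi_H(R_J)=\phi_H(R_H)$.
\end{cor}
\begin{proof}
Filtering $J/H$ by circles, we see that $\overline R_0(J)\to\overline R_0(H)$ is surjective. Hence $\phi_H(R_H)$ lies in the subring generated by $\phi_H(R_J)$ and the elements $\phi_H(e_V)^{-1}$, for $V$ an irreducible $J$-representation of dimension at least $2$. These elements lie in $\phi_H(R_J)$ by Lemma \ref{lem:inverse}.
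\end{proof}

\subsection{The general case}

\begin{lemma}\label{lem:conductor}
For $H\subseteq G$ there is an $H$-representation $U$ with $U^H=0$ such that $\phi_H(e_Uz)$ is integral over $\phi_H(R_G)$ for all $z\in R_H$.
\end{lemma}
\begin{proof}
Put $N=N_GH$. Let $N_1/H$ be a maximal torus of $N/H$, and let $N_2/H$ be its normalizer. We have $\phi_H(R_H)=\phi_H(R_{N_1})$ by Corollary \ref{cor:cotoral}, and this ring is integral over $\phi_H(R_{N_2})$ by Lemma \ref{lem:norm}. The manifold $N/N_2$ is connected, has Euler characteristic $1$, and is fixed by $H$. Thus \eqref{eq:doublecoset} gives $\res^N_H\tr_{N_2}^N=\res^{N_2}_H$, and so $\phi_H(R_{N_2})=\phi_H(R_N)$.

Every $z\in R_H$ therefore satisfies an equation $z^d+a_1z^{d-1}+\dots+a_d=0$ in $\Phi^HR$, with $a_i\in R_N$. Take $U$ from Lemma \ref{lem:transfer} and multiply by $e_U^d$. The result is a monic equation for $\phi_H(e_Uz)$ with coefficients $\phi_H(e_U^ia_i)=\phi_H(\tr_N^G(e_U^ia_i))$.
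\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
We use induction on $H$. Given $y\in R_H$, let $\Sigma\subseteq R_H$ be the set of values at $y$ of monic polynomials over $R_G$. It is closed under products, and we must show that it contains $0$. By induction, for every proper subgroup of $H$ some element of $\Sigma$ restricts to zero there. Lemma \ref{lem:divisible} then shows that $\Sigma$ contains a multiple of $e_U$ whenever $U^H=0$.

Apply this first to the representation of Lemma \ref{lem:conductor}. It follows that $\phi_H(y)$ is integral over $\phi_H(R_G)$, so $\phi_H(x)=0$ for some $x\in\Sigma$. This means that $e_{U'}x=0$ for some $U'$ with $(U')^H=0$. Now choose a multiple $x'\in\Sigma$ of $e_{U'}$. Then $0=xx'\in\Sigma$.
\end{proof}

\section{Points of $|\MM_G|$ and prime ideals}

In this section we sort the prime ideals of $L_G$ by subgroup and height, and we show that these two invariants classify the points of $|\MM_G|$.

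\subsection{The subgroup associated to a prime ideal}

\begin{defi}
A prime ideal of $R_G$ \emph{belongs to} $H\subseteq G$ if it is the preimage under $\phi_H$ of a prime ideal of $\Phi^HR$.
\end{defi}

This condition depends only on the conjugacy class of $H$.

\begin{prop}\label{prop:strata}
Every prime ideal $\fp$ of $R_G$ belongs to exactly one conjugacy class of subgroups.
\end{prop}
\begin{proof}
If $\fp$ contains no $e_U$ with $U^G=0$, it belongs to $G$. Otherwise, Lemma \ref{lem:divisible} shows that $\fp$ contains the intersection of the kernels of finitely many restrictions to proper subgroups. So it contains the kernel of one such map $\res^G_K$. By Theorem \ref{thm:integral} and lying over, $\fp$ is the preimage of a prime ideal of $R_K$. Existence now follows by induction on $G$.

If $K$ contains no conjugate of $H$, Lemma \ref{lem:transfer} provides $t\in R_G$ such that $\phi_H(t)$ is a unit and $\phi_K(t)=0$. Thus, if $\fp$ belongs to both $H$ and $K$, each of these groups contains a conjugate of the other, and they are conjugate.
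\end{proof}

\begin{lemma}\label{lem:commutator}
Let $\fq\subseteq\fq'$ be prime ideals of $L_H$ that belong to $H$ and to $K$, respectively. Then $K$ contains $[H,H]$.
\end{lemma}
\begin{proof}
If not, choose $V$ as in Lemma \ref{lem:rep}. The element $1-e_Vc_V$ lies in $\ker\phi_H\subseteq\fq$ by Lemma \ref{lem:inverse}. It restricts to $1$ at $K$ because $V^K\neq0$, so it does not lie in $\fq'$.
\end{proof}

\subsection{Classification of points}

A prime ideal $\fp\subseteq L_G$ has \emph{label} $(H,p,n)$ if it belongs to $H$ and the formal group law classified by $L\to L_G\to\operatorname{Frac}(L_G/\fp)$ defines the point $(p,n)$ of $|\MM_{FG}|$. Let $I_{p,n}=(v_0,\dots,v_{n-1})\subseteq L$, where $v_0=p$. By \eqref{eq:geometric}, the ideal
\[ I^G_{H,p,n}=\phi_H^{-1}(I_{p,n}\cdot\Phi^HL) \]
is prime, and it is the smallest prime ideal with label $(H,p,n)$. For abelian groups these are the ideals studied in \cite{HM}.

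\begin{thm}\label{thm:points}
Labels define a bijection $|\MM_G|\to\Sub(G)/G\times|\MM_{FG}|$.
\end{thm}
\begin{proof}
A prime ideal of $S_G$ belongs to some subgroup $H$ by Proposition \ref{prop:strata}. Both units induce maps $\Phi^HL\to\Phi^HS$, so its two preimages in $L_G$ belong to $H$ as well. Their formal group laws become isomorphic over its residue field, by means of $S\to S_G$. Thus the map is well defined. The ideals $I^G_{H,p,n}$ show that it is surjective.

Two prime ideals with the same label $(H,p,n)$ come from two ring maps $\Phi^HL\to k$, and we may take a common algebraically closed field $k$ as the target. By Lazard's classification, the two formal group laws over $k$ are isomorphic. By \eqref{eq:geometricS}, an isomorphism extends the two maps to a map $\Phi^HS\to k$. The kernel of $S_G\to k$ then identifies the given prime ideals in $|\MM_G|$.
\end{proof}

For a spectral space $X$, let $X^{\con}$ denote the same set with the constructible topology, which is compact Hausdorff. A subset of $X$ is closed if and only if it is closed in $X^{\con}$ and stable under specialization. A closed subset has quasi-compact complement if and only if it is also open in $X^{\con}$.

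\begin{prop}\label{prop:constructible}
The label map $(\Spec L_G)^{\con}\to\Sub(G)/G\times|\MM_{FG}|^{\con}$ is a quotient map.
\end{prop}
\begin{proof}
It is a surjection between compact Hausdorff spaces, so we need only prove continuity. For the second coordinate this holds because $I_{p,n}$ is finitely generated for finite $n$. For the first, it suffices to show that the set of pairs $(\fp,H)$ with $\fp$ belonging to $H$ is closed in $(\Spec L_G)^{\con}\times\Sub(G)$. So let $\fp$ belong to a subgroup $K$ that is not conjugate to $H$.

If $H$ contains no conjugate of $K$, Lemma \ref{lem:transfer} gives $t\notin\fp$ with $\res^G_Ht=0$. By Section \ref{sec:subgroups}, $t$ lies in every prime ideal belonging to a subgroup near $H$. Otherwise, $K$ contains no conjugate of $H$. Then the lemma gives $t\in\fp$ with $\res^G_Ht=e_U$ and $U^H=0$, and $t$ lies in no prime ideal belonging to a subgroup near $H$. Since $V(t)$ is open and closed in the constructible topology, in both cases a neighborhood of $(\fp,H)$ misses the set in question.
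\end{proof}

\section{Inclusions between Balmer primes}\label{sec:inclusions}

We now turn to the topological side. By \cite[Theorem 1.1]{BGH20}, the assignment $(H,p,n)\mapsto P^G_{H,p,n}$ is a bijection from $\Sub(G)/G\times|\MM_{FG}|$ to $\Spec(\Sp_G^c)$. (The heights in \cite{BGH20} are shifted by one.) Moreover, for compact $X$ the type of $\Phi^HX$ at any prime is a locally constant function of $H$ \cite[Proposition 4.3]{BGH20}.

Testing on inflated spectra shows that $P^G_{K,q,m}\subseteq P^G_{H,p,n}$ forces $m\geq n$, and also $p=q$ unless $n=0$. It is therefore enough to treat one prime at a time.

\medskip
\textbf{Convention}: Throughout this section everything is localized at a fixed prime $p$. We write $P^G_{H,n}$ or $P_{H,n}$ for $P^G_{H,p,n}$. The symbol $MU$ denotes the non-equivariant spectrum, regarded as a $G$-spectrum by inflation.
\medskip

We write $K\leq_pH$ if $K\subseteq H$ and $K^{(p)}$ is cotoral in $H^{(p)}$. Note that $K\subseteq H$ always implies $K^{(p)}\subseteq H^{(p)}$.

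\begin{thm}\label{thm:inclusions}
We have $P^G_{K,m}\subseteq P^G_{H,n}$ if and only if $K$ is conjugate to a subgroup $K'\subseteq H$ such that either $n+\ell_p(H,K')\leq m<\infty$, or $m=\infty$ and $K'\leq_pH$.
\end{thm}

\subsection{Formal reductions}

\begin{lemma}\label{lem:reduction}
We have $P^G_{K,m}\subseteq P^G_{H,n}$ if and only if $P^H_{K',m}\subseteq P^H_{H,n}$ for some conjugate $K'\subseteq H$ of $K$.
\end{lemma}
\begin{proof}
For `if', take preimages under restriction. For the converse, choose a finite $K$-CW structure on $G/H$ and a point $g_jH$ in each fixed cell, and put $K_j=g_j^{-1}Kg_j\subseteq H$. Suppose that for each $j$ there is some $X_j\in P^H_{K_j,m}\setminus P^H_{H,n}$. The compact ring spectrum $Y=\bigwedge_j(X_j\wedge DX_j)$ then lies in every $P^H_{K_j,m}$ but not in $P^H_{H,n}$. Let $Z=\coind_H^GY$. The unit of $Y$ factors through $\res^G_HZ$, so $K(n)_*\Phi^HZ\neq0$.

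By the Wirthm\"uller isomorphism, $Z\simeq G_+\wedge_HY'$, where $Y'$ is a desuspension of $Y$ by a real representation. Hence $Z$ is compact, and the cells of $G/H$ give a finite filtration of $\res^G_KZ$. The layers for the non-fixed cells are induced from proper subgroups of $K$, so $\Phi^K$ annihilates them. On the other layers, $\Phi^K$ gives suspensions of the spectra $\Phi^{K_j}Y$. Thus $Z\in P^G_{K,m}\setminus P^G_{H,n}$.
\end{proof}

The known case on which we build is the following.

\begin{prop}[{\cite[Theorem 1.4]{BGH20}}]\label{prop:abelian}
Let $K\lhd H$ with $H/K$ abelian. Then $P^H_{K,m}\subseteq P^H_{H,n}$ if and only if $\pi_0(H/K)$ is a $p$-group and $m\geq n+\rank_p\pi_0(H/K)$.
\end{prop}

The cited theorem concerns the primes $P^{H/K}_{1,m}$ and $P^{H/K}_{H/K,n}$. These are the preimages of our two primes under inflation, and ours are their preimages under the geometric fixed point functor $\Sp_H^c\to\Sp_{H/K}^c$. So the two statements are equivalent. When $\pi_0(H/K)$ is a $p$-group, its rank equals $\ell_p(H,K)$.

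\subsection{Chains of subgroups and proof of inclusions}

\begin{lemma}\label{lem:length}
Let $K\subseteq H$.
\begin{enumerate}
\item If there is a chain $K=K_0\lhd\dots\lhd K_s=H$, then $H^\circ$ normalizes $K$. If all its quotients are abelian, then $K$ is cotoral in $KH^\circ$.
\item If $K$ is cotoral in $KH^\circ$, then $\ell_p(H,K)=\ell_p(\pi_0H,KH^\circ/H^\circ)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The group $K$ acts trivially on each $\Lie(K_i/K_{i-1})$. By complete reducibility, $\Lie H=\Lie K+(\Lie H)^K$, and so $H^\circ$ normalizes $K$. If the quotients are abelian, $K$ contains the $s$-th derived subgroup of $H$. Then $KH^\circ/K$ is connected and solvable, hence a torus.

2. The image of a chain in a finite quotient of $H$ is a chain in which the torus steps have become trivial. Conversely, a chain in $\pi_0H$ can be pulled back to $H$ and preceded by $K\lhd KH^\circ$.
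\end{proof}

\begin{lemma}\label{lem:leqp}
\leavevmode
\begin{enumerate}
\item The relation $\leq_p$ is transitive. It holds for $K\lhd H$ if $H/K$ is a torus or a finite $p$-group.
\item If $K\leq_pH$, then $\ell_p(H,KH^\circ)<\infty$, and $KH^\circ$ is the limit of a sequence of subgroups $H_i\supseteq K$ with $\ell_p(H_i,K)<\infty$.
\item For any $K\subseteq H$ there is a subgroup $J\subseteq H$ such that $K\leq_pJ$ and $W_HJ$ is finite of order prime to $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. If $K$ is cotoral in $J$ and $J$ is cotoral in $H$, then $H=KH^\circ$, so $K$ is cotoral in $H$ by Lemma \ref{lem:length}. This gives transitivity. In the two stated cases, $K^{(p)}$ is normal in $H$. The identity component of $H/K^{(p)}$ is a torus and its component group is a $p$-group. Hence $H^{(p)}=K^{(p)}H^\circ$, and $H^{(p)}/K^{(p)}$ is that torus.

2. We have $H^{(p)}=K^{(p)}H^\circ\subseteq KH^\circ$, and every subgroup of a finite $p$-group has finite length in it. This proves the first claim. The quotient $KH^\circ/K^{(p)}$ is the product $TF$ of the normal torus $T=H^{(p)}/K^{(p)}$ and the finite $p$-group $F=K/K^{(p)}$. Let $H_i$ be the preimage of the finite $p$-group $T[p^i]F$, where $T[p^i]$ denotes the $p^i$-torsion.

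3. Consider the subgroups $J\subseteq H$ with $K\leq_pJ$. If $J$ is maximal among them, Part 1 shows that $W_HJ$ contains neither a circle nor an element of order $p$, as required. To apply Zorn's lemma, let $(J_\alpha)$ be a totally ordered family of such subgroups, and let $J$ be the closure of its union. The tori $J_\alpha^{(p)}/K^{(p)}$ increase, so $J_\alpha^{(p)}$ equals a fixed group $O$ for all large $\alpha$. Then $O$ is normal in $J$, and an increasing union of finite $p$-groups is dense in $J/O$. In particular, $\pi_0(J/O)$ is a $p$-group. By Jordan's theorem, these finite groups have abelian normal subgroups of bounded index. So for some $d\geq1$ all $d$-th powers in $J/O$ commute, and $(J/O)^\circ$ is a torus. Thus $O$ is cotoral in $J^{(p)}=OJ^\circ$, and $K\leq_pJ$.
\end{proof}

\begin{proof}[Proof of the `if' part of Theorem \ref{thm:inclusions}]
We may assume that $K'=K$. Applying Proposition \ref{prop:abelian} along a chain gives $P_{K,m}\subseteq P_{H,n}$ whenever $\ell_p(H,K)$ is finite and $n+\ell_p(H,K)\leq m\leq\infty$. Now let $K\leq_pH$ and $X\in P_{K,\infty}$, and take $H_i$ as in Lemma \ref{lem:leqp}. Then $X\in P_{H_i,\infty}$ for all $i$. As types are locally constant, $X\in P_{KH^\circ,\infty}\subseteq P_{H,n}$.
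\end{proof}

\subsection{A dimension count}

For finite $n$, put $k_{H,n}(X)=\dim_{K(n)_*}K(n)_*\Phi^HX$. The following is a weak form of the theorem of Kuhn and Lloyd \cite{KL24} that chromatic Smith theorems imply chromatic Floyd theorems. They work with finite groups, so we include the argument. It rests on the idempotents of Jeff Smith \cite[Appendix C]{Rav92}.

\begin{lemma}\label{lem:floyd}
If $P_{K,m}\subseteq P_{H,n}$ with $m<\infty$, then every compact $X$ satisfies
\[ k_{H,n}(X)<(p-1)(k_{K,m}(X)+1). \]
\end{lemma}
\begin{proof}
Put $d=k_{K,m}(X)+1$. Let $\lambda$ be the partition with parts $\lambda_i=(p-1)(d+1-i)$ for $1\leq i\leq d$, and let $N$ be its size. The box in row $i$ and column $(p-1)t-u$, with $0\leq u\leq p-2$, has hook length $p(d+1-i-t)+u+1$, which is prime to $p$. Dividing the Young symmetrizer by the product of the hook lengths thus gives an idempotent $\varepsilon\in\Z_{(p)}[\Sigma_N]$.

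Let $M$ be a graded vector space with even part of dimension $a$ and odd part of dimension $b$, and let $\Sigma_N$ act on $M^{\otimes N}$ with the usual signs. Over $\Q$, the hook theorem of Berele and Regev \cite{BR87} says that $\varepsilon M^{\otimes N}\neq0$ if and only if $\lambda_{a+1}\leq b$, that is, $(p-1)a+b\geq(p-1)d$. The same holds over $\mathbb F_p$, since an idempotent matrix over $\Z_{(p)}$ has the same rank over both fields. In particular, $\varepsilon M^{\otimes N}$ is zero if $a+b<d$ and non-zero if $a+b\geq(p-1)d$.

Let $Y$ be a compact spectrum and $l$ finite. By the Leibniz rule, each page of the Atiyah--Hirzebruch spectral sequence for $K(l)_*(Y^{\wedge N})$ is the $N$-th tensor power over $K(l)_*$ of the same page for $Y$. The group $\Sigma_N$ acts by signed permutations on the second page, and hence on all later pages. (This is also true for $p=2$.) So the summand $\varepsilon Y^{\wedge N}$ is $K(l)$-acyclic if $\dim K(l)_*Y<d$, and it is not if $\dim K(l)_*Y\geq(p-1)d$.

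Geometric fixed points are symmetric monoidal. Hence $\varepsilon X^{\wedge N}$ lies in $P_{K,m}$, and therefore in $P_{H,n}$. It follows that $k_{H,n}(X)<(p-1)d$.
\end{proof}

The next proposition allows us to use maps that exist only after smashing with $MU$. We denote the unit of $MU$ by $\eta$.

\begin{prop}\label{prop:growth}
Assume that $P_{K,m}\subseteq P_{H,n}$ with $m<\infty$. Let $u\colon X\to X'$ be a map of compact $G$-spectra that induces an isomorphism on $K(m)_*\Phi^K$. Suppose that there is a map $f\colon X\to MU\wedge X'$ which agrees with $\eta\wedge u$ on $K(m)_*\Phi^K$ and is zero on $K(n)_*\Phi^H$. Then $X\in P_{H,n}$.
\end{prop}
\begin{proof}
Let $M_j$ be the $2j$-skeleton of $MU$ for a cell structure with only even cells, and let $s_j$ be its number of cells. For every finite $l$, the map $K(l)_*M_j\to K(l)_*MU$ is injective and its source has dimension $s_j$. By compactness, $f$ lifts to a map $f'\colon X\to M_c\wedge X'$ for some $c\geq1$. By injectivity and the K\"unneth theorem, $f'$ has the same two properties as $f$. Using a cellular approximation of the multiplication of $MU$, we form
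\[ f_j\colon M_j\wedge X\xrightarrow{1\wedge f'}M_j\wedge M_c\wedge X'\to M_{j+c}\wedge X'. \]
On $K(m)_*\Phi^K$, this map is the tensor product of the inclusion $K(m)_*M_j\to K(m)_*M_{j+c}$ with an isomorphism. On $K(n)_*\Phi^H$ it is zero. Its cofiber $C_j$ is compact and satisfies
\[ k_{K,m}(C_j)=(s_{j+c}-s_j)\,k_{K,m}(X),\qquad k_{H,n}(C_j)\geq s_j\,k_{H,n}(X). \]
Lemma \ref{lem:floyd} now gives
\[ k_{H,n}(X)<(p-1)\left(\Big(\frac{s_{j+c}}{s_j}-1\Big)k_{K,m}(X)+\frac1{s_j}\right). \]
The number $s_j$ counts the partitions of the integers $0,\dots,j$. It tends to infinity and is bounded by $e^{O(\sqrt j)}$. Hence $\liminf_js_{j+c}/s_j=1$, since otherwise $s_j$ would grow exponentially. We conclude that $k_{H,n}(X)=0$.
\end{proof}

\subsection{Spectra concentrated at one subgroup}

We say that a $G$-spectrum $Z$ is \emph{concentrated at $K$} if $\Phi^JZ=0$ for all $J$ not conjugate to $K$. Let $\PP$ be the family of proper subgroups of $G$. We use repeatedly that the functors $\Phi^J$ are jointly conservative \cite[Proposition 3.3.10]{Sch18}.

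\begin{lemma}\label{lem:projective}
Suppose that $K$ does not contain $[G,G]$ and that $Z$ is concentrated at $K$. Then $[\widetilde E\PP\wedge Z',MU\wedge Z]^G=0$ for every $G$-spectrum $Z'$.
\end{lemma}
\begin{proof}
Put $W=W_GK$. We first recall why $\Phi^K\colon\Sp_G\to\Fun(BW,\Sp)$ is fully faithful on the spectra concentrated at $K$. Let $\FF$ be the family of subgroups conjugate to a proper subgroup of $K$, and let $Z_0=\widetilde E\FF\wedge G/K_+$. This spectrum is concentrated at $K$, and $\Phi^KZ_0=W_+$. For any $Y$ concentrated at $K$ we have
\[ \map_G(Z_0,Y)\simeq Y^K\simeq\Phi^KY\simeq\map_W(\Phi^KZ_0,\Phi^KY). \]
Thus $Z_0$ is a compact generator of the category of such spectra, and $\Phi^K$ is an equivalence on maps out of it. As $\Phi^K$ preserves colimits, it is fully faithful on this category.

By Lemma \ref{lem:rep}, there is an irreducible $V$ of dimension at least $2$ with $V^K\neq0$. Then $\bP(V)$ has no $G$-fixed point, while $\bP(V)^K$ contains the $W$-space $\bP(V^K)$. The powers of the first Chern class of the tautological bundle on $\bP(V^K)_{hW}$ define a map
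\[ MU\wedge\bP(V^K)_+\to\bigvee_{0\leq i<\dim V^K}\Sigma^{2i}MU \]
in $\Fun(BW,\Sp)$, where $W$ acts trivially on $MU$. It is an equivalence on underlying spectra, hence an equivalence. Its zeroth component is the projection to $MU$, which therefore has a section. By full faithfulness, $MU\wedge Z$ is a retract of $MU\wedge Z\wedge\bP(V)_+$. Finally,
\[ [\widetilde E\PP\wedge Z',MU\wedge Z\wedge\bP(V)_+]^G\cong[\widetilde E\PP\wedge D(\bP(V)_+)\wedge Z',MU\wedge Z]^G=0, \]
because all geometric fixed points of $\widetilde E\PP\wedge D(\bP(V)_+)$ vanish.
\end{proof}

\subsection{Proof of non-inclusions}

By Lemma \ref{lem:reduction}, the `only if' part of Theorem \ref{thm:inclusions} reduces to the case $H=G$. We begin with finite heights.

\begin{prop}\label{prop:finiteheight}
If $P^G_{K,m}\subseteq P^G_{G,n}$ and $m<\infty$, then $\ell_p(G,K)\leq m-n$.
\end{prop}
\begin{proof}
Write $P=P^G_{K,m}$ and $Q=P^G_{G,n}$. We use induction on $G$ and, for fixed $G$, on $m+\dim G/K$. We prove the inequality in three cases, and then show that one of them must occur.

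\emph{Case 1: $K$ contains $[G,G]$.} This is Proposition \ref{prop:abelian}.

\emph{Case 2: $P\subseteq P_{J,l}\subseteq Q$ for some $l$ and some $J$ conjugate to neither $K$ nor $G$.} By Lemma \ref{lem:reduction} and the induction on the group, we may conjugate $J$ so that $K\subseteq J$ and $\ell_p(J,K)\leq m-l$. As $K\neq J$, this forces $l<m$ or $\dim J>\dim K$. The second induction then gives $\ell_p(G,J)\leq l-n$, and we concatenate the two chains.

\emph{Case 3: $P\subseteq P_{G_i,n}$ for a sequence of proper subgroups $G_i$ converging to $G$.} Conjugating $G_i$ does not change its distance to $G$. So, as in Case 2, we may assume that $K\subseteq G_i$ and $\ell_p(G_i,K)\leq m-n$. After deleting or inserting trivial steps, the chains realizing this bound all have $s=m-n+\dim G$ steps. Since $\Sub(G)$ is compact, a subsequence of these chains converges termwise to a chain $K=K_0\subseteq\dots\subseteq K_s=G$. The relations $[K_j,K_j]\subseteq K_{j-1}$ pass to the limit. By Lemma \ref{lem:length}, $K$ is cotoral in $KG^\circ$. For large $i$ the group $G_i$ surjects onto $\pi_0G$, and so
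\[ \ell_p(G,K)=\ell_p(\pi_0G,KG^\circ/G^\circ)\leq\ell_p(G_i,K)\leq m-n. \]

Now suppose that none of these cases holds. We derive a contradiction in three steps.

\emph{Step 1: Isolating $K$ and $G$.} Let $h(J)\leq m$ be the largest $l$ with $P\subseteq P_{J,l}$, and put $h(J)=-1$ if there is none. Since types are locally constant, each set $\{J\mid h(J)\geq l\}$ is closed in $\Sub(G)$. Let $\mathcal D$ be obtained from $\{J\mid h(J)\geq n\}$ by removing $G$ and the conjugates of $K$. The group $G$ is not a limit point of $\mathcal D$, because Case 3 fails. Nor is any conjugate of $K$: nearby subgroups are subconjugate to $K$, whereas every member of $\mathcal D$ properly contains a conjugate of $K$, by Lemma \ref{lem:reduction}. So $\mathcal D$ is compact.

For $J\in\mathcal D$ we have $P_{J,h(J)}\not\subseteq Q$, because Case 2 fails. Choose a compact $X_J\notin Q$ with $\type(\Phi^JX_J)>h(J)$. Then $\type(\Phi^{J'}X_J)>h(J')$ for all $J'$ in a neighborhood of $J$. Finitely many of these neighborhoods cover $\mathcal D$. Let $X$ be the smash product of the corresponding $X_J$ with the inflation of a compact spectrum of type $n$. Then
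\begin{equation}\label{eq:isolate}
X\notin Q,\qquad\type(\Phi^JX)>h(J)\ \text{ for all $J$ conjugate to neither $K$ nor $G$}.
\end{equation}

\emph{Step 2: Localizing at $P$.} Let $\bS\to\bS_P$ be the finite localization of the sphere that annihilates $P$, see \cite[Section 3.3]{HPS97}. Thus $\bS_P\wedge Y=0$ for all $Y\in P$, and $\bS\to\bS_P$ is a filtered colimit of maps $u_\alpha\colon\bS\to Y_\alpha$ whose cofibers lie in $P$. Since $P\subseteq Q$, all the maps $\bS\to Y_\alpha\to\bS_P$ induce isomorphisms on both $K(m)_*\Phi^K$ and $K(n)_*\Phi^G$.

Let $J$ be conjugate to neither $K$ nor $G$. By the definition of $h$, there is some $Y\in P$ with $\type(\Phi^JY)\leq h(J)+1$. By \eqref{eq:isolate} and the thick subcategory theorem, $\Phi^JX$ lies in the thick subcategory generated by $\Phi^JY$. Hence $\Phi^J(\bS_P\wedge X)=0$. It follows that $Z=E\PP_+\wedge\bS_P\wedge X$ is concentrated at $K$.

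\emph{Step 3: Splitting over $MU$.} The cofiber of $Z\to\bS_P\wedge X$ is $\widetilde E\PP\wedge\bS_P\wedge X$. Because Case 1 fails, Lemma \ref{lem:projective} shows that the unit $Z\to MU\wedge Z$ extends over $\bS_P\wedge X$. Consider the composite
\[ g\colon X\to\bS_P\wedge X\to MU\wedge Z\to MU\wedge\bS_P\wedge X. \]
The map $\Phi^Gg$ is null, since $\Phi^GZ=0$. The map $\Phi^Kg$ is the one induced by the units of $MU$ and $\bS_P$, since $\Phi^KZ\to\Phi^K(\bS_P\wedge X)$ is an equivalence. By compactness, $g$ lifts to a map $f\colon X\to MU\wedge Y_\alpha\wedge X$ for some $\alpha$. By Step 2, the maps $f$ and $u=u_\alpha\wedge X$ satisfy the hypotheses of Proposition \ref{prop:growth}. Hence $X\in Q$, contradicting \eqref{eq:isolate}.
\end{proof}

At infinite height the Burnside ring suffices. The argument is close to the description of the prime ideals of that ring by tom Dieck \cite{tD79} and by Bauer and May \cite{BM88}.

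\begin{prop}\label{prop:infiniteheight}
If $P^G_{K,\infty}\subseteq P^G_{G,n}$, then $K\leq_pG$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:leqp}, there is a subgroup $J$ with $K\leq_pJ$ and $W_GJ$ finite of order prime to $p$. Let $x\colon\bS\to\bS$ be the class of $G/J$ in the Burnside ring. The degree $d_H$ of $\Phi^Hx$ is the Euler characteristic of $(G/J)^H$. If $P_{K,\infty}\subseteq P_{H,0}$, then $d_K\equiv d_H$ modulo $p$; otherwise the cofiber of $x-d_H$ would lie in the first ideal but not in the second. This applies to $H=G$ by assumption, and to $H=J$ by the `if' part of the theorem. So $d_G\equiv d_J=|W_GJ|\not\equiv0$. Thus $G/J$ has a $G$-fixed point, and $J=G$.
\end{proof}

Propositions \ref{prop:finiteheight} and \ref{prop:infiniteheight} complete the proof of Theorem \ref{thm:inclusions}.

\section{The topology on the Balmer spectrum}

In this section we describe the supports of compact $G$-spectra, which form a basis of closed sets. That they are determined by the inclusions and by the topology of $\Sub(G)$ is shown in \cite{BGH20}. We give the short deduction in the form that we need, working integrally again.

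\begin{lemma}\label{lem:patch}
The bijection $\Sub(G)/G\times|\MM_{FG}|^{\con}\to\Spec(\Sp_G^c)^{\con}$ is a homeomorphism.
\end{lemma}
\begin{proof}
Both spaces are compact Hausdorff, so it suffices to show that the support of each compact $X$ is open and closed in the source. Replacing $X$ by $X\vee\Sigma X$, we may assume that it is a desuspension of a finite $G$-CW complex by a representation. By Section \ref{sec:subgroups}, the homotopy type of $\Phi^HX$ is then locally constant in $H$. The support of each $\Phi^HX$ is open and closed in $|\MM_{FG}|^{\con}$, and the claim follows.
\end{proof}

\begin{defi}
An inclusion of Balmer primes is \emph{elementary} if it can be written as $P^G_{K,p,m}\subseteq P^G_{H,p,n}$, where $K\lhd H$, the quotient $H/K$ is abelian, $\pi_0(H/K)$ is a $p$-group, and $n+\rank_p\pi_0(H/K)\leq m\leq\infty$. A set $C$ of Balmer primes is \emph{stable} if $Q\in C$ implies $P\in C$ for every elementary inclusion $P\subseteq Q$.
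\end{defi}

\begin{thm}\label{thm:topology}
A subset $C\subseteq\Spec(\Sp_G^c)$ is the support of a compact $G$-spectrum if and only if it is stable and is open and closed in $\Sub(G)/G\times|\MM_{FG}|^{\con}$. The analogous statement holds $p$-locally.
\end{thm}
\begin{proof}
By \cite[Propositions 2.9 and 2.14]{Bal05}, the specializations of a prime are the primes contained in it, and the supports are the closed sets with quasi-compact complement. In view of Lemma \ref{lem:patch}, the conditions are necessary. For sufficiency, let $C$ satisfy them and let $P_{K,p,m}\subseteq P_{H,p,n}\in C$. We must show that $P_{K,p,m}\in C$. If $m$ is finite, Theorem \ref{thm:inclusions} factors the inclusion into elementary ones, and we are done.

If $m=\infty$, we may assume that $K\leq_pH$. As $C$ is open, we may also assume that $n$ is finite. Take $H_i$ as in Lemma \ref{lem:leqp}. By stability, $P_{KH^\circ,p,n'}\in C$ for some finite $n'$. By openness, $P_{H_i,p,n'}\in C$ for some $i$. By stability again, $P_{K,p,\infty}\in C$. The $p$-local proof is the same.
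\end{proof}

\begin{cor}\label{cor:types}
A function $f\colon\Sub(G)/G\to\N\cup\{\infty\}$ is the type function of a compact $p$-local $G$-spectrum if and only if it is locally constant and, for $K\lhd H$, satisfies $f(K)\leq f(H)$ when $H/K$ is a torus and $f(K)\leq f(H)+1$ when $H/K$ is a cyclic $p$-group.
\end{cor}
\begin{proof}
A compact spectrum has type function $f$ if and only if its support is the set of all $P_{H,p,n}$ with $f(H)<\infty$ and $n\geq f(H)$. This set is open and closed in the constructible topology precisely when $f$ is locally constant. It is stable precisely when the inequalities hold.
\end{proof}

\section{Comparison with $G$-spectra}

It remains to put the two sides together. We define
\[ \kappa_G\colon\Spec L_G\to\Spec(\Sp_G^c) \]
by sending a prime ideal with label $(H,p,n)$ to $P^G_{H,p,n}$. By Theorem \ref{thm:points}, it induces a bijection from $|\MM_G|$, and the invariant subsets of $\Spec L_G$ are the preimages under $\kappa_G$.

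\subsection{Lifting inclusions}

For abelian $A$, the pair $(L_A,S_A)$ is the ungraded Hopf algebroid presenting $\MM_{FG}^A$, and $|\MM^A_{FG}|$ is the set $|\MM_A|$ with the quotient topology \cite[Sections 3.2 and 4.1]{HM}. We use the results of Hausmann and Meier in the following form.

\begin{thm}[{\cite[Theorems 1.1, 1.3 and 1.6]{HM}}]\label{thm:HM}
Let $A$ be abelian. Then $\kappa_A$ is continuous. If $\pi_0A$ is a $p$-group and $m\geq n+\rank_p\pi_0A$, then $I^A_{A,p,n}\subseteq I^A_{1,p,m}$.
\end{thm}

\begin{prop}\label{prop:lifting}
Let $P$ and $Q$ be Balmer primes. There are prime ideals $\fp\subseteq\fp'$ of $L_G$ with $\kappa_G(\fp)=Q$ and $\kappa_G(\fp')=P$ if and only if there is an elementary inclusion $P\subseteq Q$.
\end{prop}
\begin{proof}
Let $\fp\subseteq\fp'$, where $\fp$ has label $(H,p,n)$. Then $\fp$ is the preimage of a prime ideal $\fq\subseteq L_H$ with the same label. By Theorem \ref{thm:integral} and going up, some prime ideal $\fq'\supseteq\fq$ lies over $\fp'$. Let $(K,q,m)$ be its label, which is then also the label of $\fp'$. By Lemma \ref{lem:commutator}, $K$ contains $[H,H]$. Put $A=H/[H,H]$ and $B=K/[H,H]$. Inflation induces maps $\Phi^AL\to\Phi^HL$ and $\Phi^BL\to\Phi^KL$. So the preimages of $\fq\subseteq\fq'$ in $L_A$ have labels $(A,p,n)$ and $(B,q,m)$. Continuity of $\kappa_A$ gives $P^A_{B,q,m}\subseteq P^A_{A,p,n}$. We may therefore take $p=q$, and Proposition \ref{prop:abelian} shows that $H/K\cong A/B$ satisfies the conditions for an elementary inclusion.

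Conversely, let $P_{K,p,m}\subseteq P_{H,p,n}$ be elementary, and put $A=H/K$. Pull back the inclusion $I^A_{A,p,n}\subseteq I^A_{1,p,m}$ along
\[ L_G\xrightarrow{\res^G_H}L_H\xrightarrow{\rho}L_A. \]
By Construction \ref{con:rho}, $\rho$ induces maps of $L$-algebras $\Phi^HL\to\Phi^AL$ and $\Phi^KL\to L$ compatible with this composite. Hence the two preimages have labels $(H,p,n)$ and $(K,p,m)$.
\end{proof}

\begin{cor}\label{cor:closed}
Let $C\subseteq\Spec(\Sp_G^c)$. Then $\kappa_G^{-1}(C)$ is closed if and only if $C$ is stable and closed in the constructible topology. It is closed with quasi-compact complement if and only if $C$ is the support of a compact $G$-spectrum.
\end{cor}
\begin{proof}
By Proposition \ref{prop:lifting}, $\kappa_G^{-1}(C)$ is stable under specialization if and only if $C$ is stable. By Proposition \ref{prop:constructible} and Lemma \ref{lem:patch}, $\kappa_G$ is a quotient map for the constructible topologies. This proves the first claim, and together with Theorem \ref{thm:topology} it proves the second.
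\end{proof}

\subsection{The universal support theory}

We can now prove Theorems \ref{thm:main} and \ref{thm:introsupport}.

\begin{thm}\label{thm:support}
The map $\kappa_G$ induces a homeomorphism $|\MM_G|\to\Spec(\Sp_G^c)$. For every compact $G$-spectrum $X$ we have
\[ \supp_{MU}(X)=\kappa_G^{-1}(\supp X), \]
and these sets are exactly the invariant subsets $V(I)$ with $I$ finitely generated. In particular, $\supp_{MU}$ defines the universal support theory on compact $G$-spectra.
\end{thm}
\begin{proof}
The sets $V(I)$ with $I$ finitely generated are the closed sets with quasi-compact complement. By Corollary \ref{cor:closed}, the invariant ones are exactly the sets $\kappa_G^{-1}(\supp X)$. So our bijection matches the defining bases of closed sets, and it is a homeomorphism.

It remains to compute $\supp_{MU}(X)$. The spectrum $(MUP_G)_\fp\wedge X$ is non-trivial if and only if one of its geometric fixed point spectra is. At $H$, the homotopy groups of the latter are the localization at $\phi_H(L_G\setminus\fp)$ of the module
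\[ M_H=\Phi^HL\otimes_LMUP_*(\Phi^HX). \]
This localization is non-zero if and only if $\phi_H^{-1}(\fq)\subseteq\fp$ for some prime $\fq$ in the support of $M_H$. By the non-equivariant theory, the support of $MUP_*(\Phi^HX)$ in $\Spec L$ is the preimage of the Balmer support of $\Phi^HX$ in $|\MM_{FG}|$. Since $\Phi^HL$ is flat over $L$, a prime $\fq$ lies in the support of $M_H$ if and only if $\kappa_G(\phi_H^{-1}\fq)\in\supp X$. By Proposition \ref{prop:strata}, we conclude that $\fp\in\supp_{MU}(X)$ if and only if $\fp$ contains a member of $\kappa_G^{-1}(\supp X)$. As that set is closed, this means that $\fp$ is itself a member.
\end{proof}

\subsection{The quotient topology}

\begin{thm}\label{thm:quotient}
The map $\Spec L_G\to|\MM_G|$ is a quotient map of topological spaces if and only if $G^\circ$ is central in $G$.
\end{thm}
\begin{proof}
By Corollary \ref{cor:closed}, we must decide whether every stable, constructibly closed subset of the Balmer spectrum is closed. Suppose that $G^\circ$ is central. Then every $K\subseteq H$ is cotoral in $KH^\circ$, so $K\leq_pH$ implies $\ell_p(H,K)<\infty$ by Lemma \ref{lem:leqp}. By Theorem \ref{thm:inclusions}, every inclusion is a finite composite of elementary ones. Hence stable sets are stable under specialization, as required.

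Now suppose that $G^\circ$ is not central, and let $T$ be a maximal torus. The normalizer $N_GT$ acts non-trivially on $T$. Every component of $N_GT$ contains an element of finite order, so some $g\in N_GT$ of $p$-power order acts non-trivially, for some prime $p$. Put $H=T\langle g\rangle$ and
\[ C=\{P^G_{J,p,\infty}\mid J\text{ is subnormal in }H\}. \]
This set is stable. By Lemma \ref{lem:length}, and because $H/T$ is abelian, a subgroup of $H$ is subnormal if and only if $T$ normalizes it. This is a closed condition, so $C$ is constructibly closed.

The finite $p$-groups $H_i=T[p^i]\langle g\rangle$ converge to $H$ and satisfy $H_i\leq_pH$. So the primes $P_{H_i,p,\infty}$ are specializations of $P_{H,p,\infty}\in C$. A finite group normalized by $T$ is centralized by $T$. If $C$ were closed, every $H_i$ would therefore be subconjugate to the centralizer of $T$ in $H$. The same would then hold for the limit $H$, which is impossible because this centralizer is a proper subgroup of $H$.
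\end{proof}

\subsection{Invariant prime ideals}

An ideal $I\subseteq L_G$ is \emph{invariant} if $\eta_L(I)S_G=\eta_R(I)S_G$. In that case $V(I)$ is an invariant subset. For non-abelian groups, the next proof rules out even this weaker property at some point.

\begin{thm}\label{thm:invariantprimes}
Every point of $|\MM_G|$ is the image of an invariant prime ideal if and only if $G$ is abelian.
\end{thm}
\begin{proof}
For abelian groups this is \cite[Theorem 1.2]{HM}. Let $G$ be non-abelian. Then $G$ has a finite non-abelian subgroup: either $G^\circ$ contains $SU(2)$ or $SO(3)$, or $G^\circ$ is a torus and $G$ is a limit of finite subgroups. Let $H$ be a minimal such subgroup. It is solvable by the theorem of Miller and Moreno, so it has an abelian normal subgroup $K$ of some prime index $p$.

Suppose that $\fp$ has label $(H,p,0)$ and that $V(\fp)$ is invariant. By Corollary \ref{cor:closed}, $V(\fp)$ is the preimage of a stable set, so it contains $\fp'=I^G_{K,p,\infty}$. As in the proof of Proposition \ref{prop:lifting}, the inclusion $\fp\subseteq\fp'$ lifts to an inclusion $\fq\subseteq\fq'$ in $L_H$, where $\fq$ belongs to $H$ and $\fq'$ has label $(K',p,\infty)$. Here $K'$ is normal in $H$ and $G$-conjugate to $K$. The prime ideals $I^H_{K',p,\infty}\subseteq\fq'$ both lie over $\fp'$. They are therefore equal, by incomparability for integral extensions.

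Since $H$ is non-abelian and $H/K'$ is cyclic, $K'$ is not central. So some character $\chi$ of $K'$ has $p$ distinct conjugates under $H$. The transfer $x=\tr_{K'}^H(e_\chi)$ satisfies $\phi_H(x)=0$, and hence $x\in\fq$. On the other hand, $\phi_{K'}(x)$ is a sum of $p$ distinct variables in \eqref{eq:geometric}, and so it is non-zero modulo $I_{p,\infty}$. Thus $x\notin\fq'$, a contradiction.
\end{proof}

\end{document}
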